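\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BF}{\mathbb F}
\newcommand{\BG}{\mathbb G}
\newcommand{\CB}{\mathcal B}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\CX}{\mathcal X}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\End}{\mathrm{End}}
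\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\nul}{\mathrm{nul}}
\newcommand{\RG}{R\Gamma}
\newcommand{\DR}{\mathrm{DR}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\fam}[1]{\langle #1\rangle}

\title[Homotopy groups of Bousfield-Kuhn functors]
{Homotopy groups of Bousfield-Kuhn functors\\ on odd spheres at all heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the $K(n)$-local unstable $v_n$-periodic homotopy groups of
$S^{2m+1}$, for all primes, heights and degrees, up to torsion whose exponent
is bounded by a polynomial in $m$. The answer extends the formula of Mahowald
and Thompson from height $1$ to height $n$. In particular, the exponent $p^m$
of Cohen, Moore and Neisendorfer is attained at every height up to a polynomial
factor.
\end{abstract}

\maketitle

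\section{Introduction}

Serre showed that the homotopy groups of $S^{2m+1}$ above the bottom one are
finite. At an odd prime $p$, their $p$-primary parts are killed by $p^m$
\cite{CMN, Neis}, and Gray found elements of exactly this order \cite{Gray}.

Chromatic homotopy theory sorts this torsion into $v_n$-periodic families. The
$v_n$-periodic homotopy groups of a space $X$ are those of a spectrum
$\Phi_nX$, where $\Phi_n$ is the Bousfield-Kuhn functor \cite{Kguide}. We study
its localization $\Phi_{K(n)}=L_{K(n)}\Phi_n$. For $n=1$, the groups for spheres
were computed by Mahowald at $p=2$ and by Thompson at odd primes
\cite{Mahowald, Thompson}. Write $\nu$ for the $p$-adic valuation on $\BZ$, with
$\nu(0)=\infty$. For odd $p$ the answer is
\begin{equation}\label{MT}
 \pi_{2m+1+t}\,\Phi_{K(1)}S^{2m+1}\cong
 \begin{cases}
  \BZ/p^{\min(m,\,1+\nu(a))} & \text{if } t=2(p-1)a-s \text{ with } s\in\{1,2\},\\
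  0&\text{otherwise.}
 \end{cases}
\end{equation}

Arone and Mahowald proposed to reach larger $n$ through the Goodwillie tower
\cite{AM}. Behrens and Rezk identified the Morava $E$-homology of that tower
with a Koszul complex for power operations \cite{BR}, and Zhu computed the
cohomology of this complex for $n=2$ \cite{Zhu}. To pass from there to homotopy
groups, one must compute the cohomology of the Morava stabilizer group with
these coefficients. Wang did so for $S^3$ with $n=2$ and $p\geq5$ \cite{Wang}.
We know of no such calculation in the literature for larger odd spheres or at
larger heights.

\subsection{Main results}

We prove that a formula of the shape \eqref{MT} holds at every height, once
torsion of small exponent is disregarded. Define integers $b_s\geq0$ by
\[
 \sum_s b_s\,x^s=x^{2n-1}(1+x)\prod_{i=1}^{n-1}(1+x^{2i-1}).
\]

\begin{thm}\label{thm}
Let $p$ be any prime and let $n\geq1$. There is a constant $c$, depending only
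on $p$ and $n$, with the following property. For every $m\geq1$ and every
$t\in\BZ$ there is a homomorphism
\[
 \bigoplus_{\substack{a,\,s\,\in\,\BZ\\ 2(p^n-1)a-s\,=\,t}}
 \big(\BZ/p^{\min(m,\,\nu(a))}\big)^{\oplus b_s}
 \longrightarrow \pi_{2m+1+t}\,\Phi_{K(n)}S^{2m+1}
\]
whose kernel and cokernel have exponent at most $(m+1)^c$.
\end{thm}

The error is thus polynomial in $m$, uniformly in the stem $t$, while the main
term can have exponent $p^m$. Large torsion occurs only just below the degrees
$|v_n^a|$ with $a$ highly divisible by $p$, and each such $a$ contributes $2^n$
cyclic groups.

\begin{cor}\label{cor}
At every prime and height, the exponent of $\pi_*\Phi_{K(n)}S^{2m+1}$ is
$p^{m+O(\log m)}$. Elements of order $p^{m-O(\log m)}$ occur in each of the
stems $2(p^n-1)p^mj-(2n-1)$, $j\in\BZ$.
\end{cor}

\begin{ex}
Let $Z_a=\BZ/p^{\min(m,\nu(a))}$.
\begin{itemize}
\item When $n=2$, the theorem gives $Z_a$, $Z_a^{\oplus2}$, $Z_a$ in the stems
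$2(p^2-1)a-s$ for $s=3,4,5$.
\item When $n=3$, it gives $Z_a$ with multiplicities $1,2,1,1,2,1$ in the stems
$2(p^3-1)a-s$ for $s=5,\dots,10$.
\end{itemize}
\end{ex}

\begin{rmk}
At odd primes, Serre's splitting
$\Omega S^{2m}\simeq S^{2m-1}\times\Omega S^{4m-1}$ extends the result to even
spheres. The theorem does not determine the torsion of small exponent. It also
makes no claim about the telescopic spectrum $\Phi_nS^{2m+1}$ for $n\geq2$
(cf.~\cite{BHLS}).
\end{rmk}

\begin{rmk}
We regard the Koszul complex as a complex of lattices in vector bundles on the
Lubin-Tate open ball. On a closed ball the stabilizer group acts locally
analytically \cite{GH, Kohlhaase}, and the Gross-Hopkins period map turns the
problem into one about de Rham cohomology. We then show that the rest of the
open ball contributes little, by moving to Drinfeld's symmetric space.

The idea of using the isomorphism between the Lubin-Tate and Drinfeld towers,
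together with torsion bounds from $p$-adic Hodge theory, is due to Barthel,
Schlank, Stapleton and Weinstein. They used it to compute the rational homotopy
of the $K(n)$-local sphere \cite{BSSW}. Theorem \ref{thm} is an unstable
counterpart of their result. The vanishing argument in Section \ref{sec:bdy} is
in the spirit of the Tate-Sen method. The relation between torsion points and
the Bruhat-Tits building that it exploits was studied in depth by Fargues
\cite{Fargues}.
\end{rmk}

\subsection{A comparison to heights $1$ and $2$}

For $n=1$ and $p$ odd, Theorem \ref{thm} agrees with \eqref{MT}, and the error is
killed by $p$. For $n=2$ and $p\geq5$, the stems $-3,-4,-4,-5$ obtained from
$a=0$ are those of the divisible summands in the homotopy of the $E(2)$-local
sphere \cite{SY, Behrens}. At this height the error is no longer bounded. Zhu's
calculation shows that it must grow at least linearly in $m$, so a polynomial
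bound is the right kind of bound.

\begin{prop}
Let $n=2$, $p\geq5$ and $j\geq1$. If $m\geq(p+1)(j+p^{j-1})$, then
$\pi_*\Phi_{K(2)}S^{2m+1}$ has an element of order $p^j$ in a stem where the sum
in Theorem \ref{thm} is zero.
\end{prop}

\begin{proof}
We use the notation of Section \ref{sec:koszul}. The Koszul complex
$C^0\to C^1\to C^2$ consists of finite free $E_0$-modules, with $C^0=\omega^w$.
Its cohomology is a single module $B$ in degree $2$ \cite[Section 3]{Zhu}.
Taking local cohomology gives
\[
 H^0_\fm(B)\cong\ker\big(H^2_\fm(C^0)\to H^2_\fm(C^1)\big).
\]
The first differential is multiplication by $\pm b^m$, where
$b^{p+1}\in\fm A_1$ \cite[Section 2.1]{Zhu}. So the kernel contains every class
killed by $\fm^{j+p^{j-1}}$.

For large $r$, the class $v_2^{p^r}/(p^jv_1^{p^{j-1}})$ of \cite{MRW} is such a
class. It is $G$-invariant and has order $p^j$. It therefore gives an element of
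order $p^j$ in the group $E_2^{2,2w}$ of Proposition \ref{prop:ss}, with
$(p-1)\mid w$. That spectral sequence collapses, since $E_2^{s,2w}=0$ unless
$s\leq6$ and $(p-1)\mid w$. The stem $2w-2$ is not congruent to $-3$, $-4$ or
$-5$ modulo $2(p-1)$.
\end{proof}

\section{Koszul complexes and flags of subgroups}\label{sec:koszul}

Let $W$ be the ring of Witt vectors of $\BF_{p^n}$, and let $F=W[1/p]$. Let $E$
be the Morava $E$-theory of the Honda formal group of height $n$ over
$\BF_{p^n}$. The ring $E_0=W[\![u_1,\dots,u_{n-1}]\!]$ has maximal ideal $\fm$
and carries the universal deformation $\BG$. We have $E_{2w}=\omega^w$, where
$\omega$ is the module of invariant differentials. Fix a generator $u$ of
$\omega$.

The stabilizer group $G=\CO_D^\times$ acts $W$-linearly on these modules, where
$D$ is the division algebra of invariant $1/n$ over $\BQ_p$. Let
$\chi\colon G\to W^\times$ be the Teichm\"uller lift of the character of
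$\omega/\fm\omega$. It has order $p^n-1$. Group cohomology will always be
continuous, and coefficients may be complexes.

A \emph{constant} may depend on $p$, on $n$ and on the cohomological degree at
hand, but not on $m$ or $w$. A collection of groups is \emph{uniformly torsion}
if a constant power of $p$ kills all of them. A map of complexes is an
\emph{isogeny} if the cohomology of its cone is uniformly torsion in each degree.

Let $A_{r_1,\dots,r_k}$ be the finite free $E_0$-algebra that classifies chains
of subgroups $0=H_0<H_1<\dots<H_k$ of $\BG$ with $|H_i/H_{i-1}|=p^{r_i}$
\cite{Str}. Pulling back differentials identifies $\omega_{\BG/H_k}$ with
$e\cdot\omega$, where $e$ is the derivative of $\BG\to\BG/H_k$. This element
divides a power of $p$. For $m\geq1$ and $w\in\BZ$, define a complex
$\CB=\CB_{m,w}$ by
\[
 \CB^k=\bigoplus_{\substack{r_i\geq1\\ r_1+\dots+r_k\leq n}}
 e^{-m}A_{r_1,\dots,r_k}\otimes_{E_0}\omega^w ,
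\]
with coboundary
\begin{equation}\label{cob}
 (df)(H_1,\dots,H_{k+1})=\sum_{i=1}^{k+1}(-1)^i
 f(H_1,\dots,\widehat{H_i},\dots,H_{k+1}).
\end{equation}

Let $\Gamma$ be the ring of additive power operations, and let $\nul$ be $E_0$
with all operations of positive weight acting by zero. Then $\CB$ is the cobar
complex for $\Ext_\Gamma(\omega^m,\omega^{m+w}\otimes\nul)$, with the terms of
weight $r=\sum r_i>n$ discarded. By Rezk's theorem, the weight $r$ graded piece
of the cobar complex has cohomology only in degree $r$, and has none if $r>n$
\cite{koszul}. Hence $\CB$ maps by a $G$-equivariant quasi-isomorphism onto the
Koszul complex $\mathcal C^\bullet(\omega^m,\omega^{m+w}\otimes\nul)$ of
\cite[\S7.3]{h2}.

\begin{prop}\label{prop:ss}
There is a spectral sequence, concentrated in even internal degrees,
\[
 E_2^{s,2w}=H^s(G;\CB_{m,w})\Longrightarrow
 W\otimes_{\BZ_p}\pi_{2m+1+2w-s}\,\Phi_{K(n)}S^{2m+1}.
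\]
There is a constant $s_0$ such that $d_r=0$ for $r>s_0$ and the filtration on the
abutment is zero from stage $s_0$ on.
\end{prop}

\begin{proof}
Work $K(n)$-locally, and let $X=\Sigma^{-2m-1}\Phi_{K(n)}S^{2m+1}$. The
Goodwillie tower gives $X$ a finite filtration with layers $\Sigma^{-k}L_k$ for
$0\leq k\leq n$. By \cite[Sections 5 and 9]{BR}, each $E^\wedge_*L_k$ is finite
free and even, and the attaching maps make $E^\wedge_{2w}L_\bullet$ into the
Koszul complex above (see \cite[\S2.13]{h2} and \cite[Section 4]{Zhu} for the
indexing). This identification is natural for automorphisms of the commutative
ring spectrum $E$.

Let $I$ be the fiber of $S^0\to E$. Form the smash product of this filtration
with the Adams filtration $I^{\wedge\bullet}$, and call its stages $X^s$. The
resulting $E_1$-term is the total complex of normalized continuous cochains of
$G\rtimes\mathrm{Gal}(\BF_{p^n}/\BF_p)$ with values in the Koszul complex
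\cite{DH}. Tensoring with $W$ removes the Galois group, by Galois descent.

The map $X^{s+n}\to X^s$ factors through $I^{\wedge s}\wedge X$. By the
Hopkins-Ravenel smash product theorem, $I^{\wedge j}\to S^0$ is null for some $j$
\cite[Section 10]{Mathew}. So $X^{s+n+j}\to X^s$ is null for all $s$, and we take
$s_0=n+j$.
\end{proof}

\subsection{The flag complex}

Let $V=\BF_p^n$, and let $L$ be the ring that classifies Drinfeld level
structures $V\to\BG$. Write $x_v\in L$ for the coordinate of the point indexed
by $v$. We recall the following from \cite[Section 4]{Drinfeld} and \cite{Str}.

The ring $L$ is regular local, and the $x_v$ for $v$ in a basis are regular
parameters. It is finite free over $E_0$, and $L[1/p]$ is Galois over $E_0[1/p]$
with group $\GL(V)$. A subspace $H\subset V$ defines a subgroup of $\BG$ over
$L$. Up to a unit, the quotient isogeny has derivative
\[
 e(H)=\prod_{0\neq v\in H}x_v .
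\]
In particular, $e(V)$ is a unit multiple of $p$. The action of $G$ commutes with
that of $\GL(V)$ and multiplies each $x_v$ by a unit.

Define $\CK=\CK_{m,w}$ by
\begin{equation}\label{flag}
 \CK^k=\Big(\bigoplus_{0<H_1<\dots<H_k\leq V}e(H_k)^{-m}L\otimes_{E_0}\omega^w
 \Big)^{\GL(V)},
\end{equation}
again with coboundary \eqref{cob}.

\begin{lem}\label{lem:flag}
Restriction to flags in $V$ is a $G$-equivariant isogeny $\CB\to\CK$.
\end{lem}

\begin{proof}
Filter both sides by the order $p^r$ of the last subgroup. On the $r$th graded
piece we get a map of finite complexes of finite $A_r$-modules. It depends on
$(m,w)$ only through tensoring with a free $A_r$-module of rank one. So it is
enough to show that it is a quasi-isomorphism after inverting $p$.

We check this at a geometric point of $A_r[1/p]$, with subgroup $H$. For $r>0$,
the source becomes a shift of the reduced cochain complex of the poset of proper
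nonzero subgroups of $H$. If $pH=0$, the target is the same complex. Otherwise
the target is zero, and the poset is contractible by $H'\leq H'+pH\geq pH$.
\end{proof}

Fix a complete flag $0=V_0<V_1<\dots<V_n=V$, and put $e_s=e(V_s)$. For
$S\subset\{1,\dots,n-1\}$, let $A_S\subset L$ be the ring of invariants of the
stabilizer of $(V_s)_{s\in S}$. Put $e_S=e_{\max S}$ and $e_\emptyset=1$.
Separate the flags in \eqref{flag} according to whether they end with $V$. This
exhibits $\CK$ as the total complex of the cube
\begin{equation}\label{cube}
 S\longmapsto\big[\,e_S^{-m}A_S\hookrightarrow p^{-m}A_S\,\big]\otimes\omega^w ,
\end{equation}
where the two terms lie in degrees $|S|$ and $|S|+1$. In particular, $\CK$ is
quasi-isomorphic to a complex killed by $p^m$.

\begin{lem}\label{lem:AS}
Let $S=\{s_1<\dots<s_k\}$. Put $y_1=e_{s_1}$, $y_i=e_{s_i}/e_{s_{i-1}}$ for
$1<i\leq k$, and $y_{k+1}=p/e_S$. There are elements $z_j$ such that
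\[
 A_S=W[\![y_1,\dots,y_{k+1},z_1,\dots,z_{n-k-1}]\!]/(y_1\cdots y_{k+1}-p).
\]
In particular, $A_S$ is regular, and so it is finite free over $E_0$.
\end{lem}

\begin{proof}
The associated graded ring of $L$ is the symmetric algebra on
$V\otimes\BF_{p^n}$, and $x_v$ has leading term $v$. The invariants of the
parabolic subgroup in this symmetric algebra form a polynomial ring \cite{KM}.
Each step $H'<H$ of the flag, including the last step up to $V$, contributes as
generators the coefficients of $T^{p^j}$, for $0\leq j<\dim H/H'$, in
\[
 \prod_{Q\in H/H'}\Big(T-\prod_{v\in Q}v\Big).
\]
Replacing $v$ by $x_v$ lifts these generators to $A_S$. For $j=0$ we may use the
$y_i$ as lifts instead, up to scalars. Let the $z_j$ be the remaining lifts. By
successive approximation, the displayed ring surjects onto $A_S$. Both rings are
domains of dimension $n$.
\end{proof}

\subsection{Negligible families}

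Put $\kappa(m)=\lceil\log_2(m+1)\rceil$. A family $M=(M_{m,w})$ of $W$-modules is
\emph{negligible} if $p^{c\kappa(m)}M_{m,w}=0$ for some constant $c$. For any
family, set
\[
 \fam M=\Big(\prod_{m,w}M_{m,w}\Big)[\varpi^{-1}],
 \qquad \varpi=(p^{\kappa(m)})_{m,w}.
\]
This is an exact functor with values in modules over the $F$-algebra $\fam W$. A
family of operators with denominators $p^{O(\kappa(m))}$ acts on $\fam M$. If
each $M_{m,w}$ is killed by some power of $p$, then $\fam M=0$ if and only if $M$
is negligible.

Let $\CM$ be the open unit ball over $F$ with coordinates $u_i$. Normalize
valuations by $\val p=1$. For $\ell$ prime to $p$, let $Z(\ell)\subset\CM$ be the
$G$-stable closed ball on which $\val u_i\geq1/\ell$ for all $i$. Its ring of
power-bounded functions is
\[
 R(\ell)=\widehat{\bigoplus_\alpha}\ W\cdot p^{-\lfloor|\alpha|/\ell\rfloor}u^\alpha ,
\]
where $u^\alpha$ runs over the monomials in the $u_i$. Note that
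$\fm^\ell\subset pR(\ell)$. For each integer $c\geq1$, write $Z_c$ and $R_c$ for
the families obtained by taking $\ell=p^{c\kappa(m)}+1$. The $R_c$ form an
inverse system, and pro-objects below are indexed by $c$.

\section{Computing on closed balls}\label{sec:int}

Put $\mu=\mu(m,w)=\min(m,\nu(w))$ if $p^n-1$ divides $w$, and $\mu=0$ otherwise.
This section proves the following.

\begin{prop}\label{prop:int}
The pro-module $\{\fam{H^s(G;\CK\otimes_{E_0}R_c)}\}_c$ over $\fam W$ is
isomorphic to the constant one $\fam{W/p^\mu}^{\oplus b_s}$.
\end{prop}

\subsection{Passing to the Lie algebra}

We need Lazard's comparison theorem with an error that depends only on the
dimension of the group (cf.~\cite{HKN}).

\begin{lem}\label{lem:laz}
Let $\fl$ be a Lie algebra, free of rank $r$ over $\BZ_p$, with
$[\fl,\fl]\subset p^3\fl$, and let $U=\exp\fl$. Let $M$ be a $p$-complete
torsion-free module with a continuous $U$-action that is trivial modulo $p^2$.
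Then $p^{-2}\fl$ acts on $M$, and there is a natural map
\[
 C^\bullet(p^{-2}\fl;M)\to\RG(U;M)
\]
from the Chevalley-Eilenberg complex whose cone is killed by $p^{2r+4}$.
\end{lem}

\begin{proof}
The action of $\fl$ is the logarithm of the action of $U$, and so it is divisible
by $p^2$. Thus $M$ is a module over the $p$-completed enveloping algebra
$\mathcal U$ of $p^{-2}\fl$. The ring $\mathcal U/p$ is a polynomial ring
$\BF_p[Y_1,\dots,Y_r]$. The exponential gives a ring map
$\BZ_p[\![U]\!]\to\mathcal U$.

Filter $\BZ_p[\![U]\!]$ by giving $p$ degree $1$ and the elements $g_i-1$ degree
$2$, where the $g_i$ are the exponentials of a basis of $\fl$. The graded ring is
$\BF_p[\pi,X_1,\dots,X_r]$. The Koszul complex on the $X_i$ lifts to a filtered
free resolution $P$ of $\BZ_p$ \cite[V.2.2]{Lazard}. The map to $\mathcal U$
respects filtrations, where $\mathcal U$ has the $p$-adic one, and it sends $X_i$
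to $\pi^2Y_i$.

Hence the differential of $\mathcal U\otimes P$ is $p^2d'$, where $d'$ reduces
modulo $p$ to the Koszul differential on the $Y_i$. It follows that
$(\mathcal U\otimes P,d')$ resolves $\BZ_p$. So the cone of
$(\mathcal U\otimes P,p^2d')\to\BZ_p$ has homology killed by $p^2$.

Lift this last map to the Chevalley-Eilenberg resolution. The lift is unique up
to homotopy, which gives naturality. Its cone is a complex of free modules in
$r+2$ degrees with homology killed by $p^2$, so $p^{2r+4}$ is null-homotopic on
it. Now apply $\Hom_{\mathcal U}(-,M)$.
\end{proof}

Write $\fm_S$ for the maximal ideal of $A_S$, and fix $q$ with
$\fm_S^q\subset\fm A_S$ for all $S$.

\begin{lem}\label{lem:an}
For each $c$ there is a constant $r\geq3$ with the following properties. The
group $U=1+p^{r\kappa(m)}\CO_D$ acts trivially modulo $p^2$ on $M\otimes R_c$, for
every $G$-equivariant free $A_S$-module $M$ of rank one. Moreover,
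$f^{p^{r\kappa(m)}}\in1+p^2(A_S\otimes R_c)$ for all $f\in1+\fm_S$.
\end{lem}

\begin{proof}
Choose an open pro-$p$ subgroup of $G$ that acts trivially on each
$\fm_S/\fm_S^2$. It also acts trivially on $M/\fm_SM$. So for $\gamma$ in this
subgroup, $\gamma-1$ raises the $\fm_S$-adic filtration of $M$. In $\BZ[T]$ we
have
\[
 T^{p^{j+2}}-1\in\big(p^3,(T-1)^{p^j}\big).
\]
Take $p^j\geq3q\ell$, where $R_c=R(\ell)$. Then $\gamma^{p^{j+2}}$ moves elements
of $M$ only by elements of $p^3(M\otimes R_c)$. In particular this holds for
$M=E_0$. The ring $R_c$ is topologically generated over $E_0$ by the $u^\alpha/p$
with $|\alpha|=\ell$, so $\gamma^{p^{j+2}}$ is trivial on $R_c/p^2$. We may take
$j=O(\kappa(m))$, which gives the first claim. Setting $T=f$ gives the second.
\end{proof}

Let $\fg=D\otimes_{\BQ_p}F\cong\gl_n(F)$. The index $[G:U]$ is invertible in
$\fam W$. By the two lemmas,
\begin{equation}\label{lie}
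 \fam{H^s(G;\CK\otimes R_c)}\cong H^s\big(\fg;\fam{\CK\otimes R_c}\big)^G ,
\end{equation}
compatibly with $c$. The superscript denotes the image of averaging over $G/U$.

\subsection{Passing to differential forms}

Let $P\subset\GL_n$ be the stabilizer of the first coordinate line, and let $\fp$
be its Lie algebra. Let $\vartheta\in\fp^\vee$ be minus the character of $\fp$ on
that line. Write $C^\bullet(\fp;w)$ for $\fam W\otimes\bigwedge^\bullet\fp^\vee$
with differential $d+w\vartheta$, where $d$ is the Chevalley-Eilenberg
differential.

For $M$ one of $A_S$, $e_S^{-m}A_S$ and $p^{-m}A_S$, let $\DR_c(M)$ be the de Rham
complex $\fam{M\otimes R_c}\otimes\bigwedge^\bullet(du_1,\dots,du_{n-1})$. This
makes sense because $A_S[1/p]$ is \'etale over $E_0[1/p]$.

\begin{lem}\label{lem:gauge}
There are isomorphisms of complexes
\[
 C^\bullet\big(\fg;\fam{M\otimes\omega^w\otimes R_c}\big)\cong
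 \DR_c(M)\otimes C^\bullet(\fp;w),
\]
compatible with $c$, with products, and with the inclusions among the modules $M$.
\end{lem}

\begin{proof}
Let $\mathbb D$ be the contravariant Dieudonn\'e module of $\BG$. It is free of
rank $n$ over $E_0$, and it contains $\omega$ as a summand. On $\CM$ it is
$G$-equivariantly isomorphic to the constant bundle given by the standard
representation of $D\otimes F$. The resulting period map $\CM\to\mathbb P^{n-1}$
is \'etale \cite[Sections 22--23]{GH}. A basis of $\mathbb D$ that starts with $u$
gives a lift $\tau\colon\CM\to\GL_n$ of the period map.

The entries of $\tau^{\pm1}$ lie in $\fam{R_c}$. Indeed, if $p^j\geq\ell$, the
$j$-fold Frobenius is an isogeny of degree $p^j$ from $\BG$ to a constant group
over $E_0/(p,\fm^\ell)$. The trivialization on $Z(\ell)$ is induced by this isogeny
and its special fiber. So it and its inverse have denominators $p^{O(j)}$.

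The map $\CM\times P\to\GL_n$, $(z,g)\mapsto\tau(z)g$, is \'etale. Consider the
right $P$-invariant forms on $\CM\times P$. In the coframe given by right-invariant
forms on $\GL_n$, they form the complex $C^\bullet(\fg;\CO)$. In the product
coframe, they form $\Omega_\CM^\bullet\otimes C^\bullet(\fp)$. The same holds on
any finite \'etale cover of $Z_c$.

The Maurer-Cartan form pulls back to
\[
 \mathrm{Ad}(\tau)\big(\tau^{-1}d\tau+dg\,g^{-1}\big).
\]
Here $\tau^{-1}d\tau$ is the connection matrix of $\mathbb D$. It is integral, and
its image in $\fg/\fp$ is the Kodaira-Spencer isomorphism over $E_0$. So the change
of coframe is an invertible matrix over $\fam{R_c}$.

Finally, $u$ corresponds to the function $(z,g)\mapsto g_{11}^{-1}$. Hence
$d(u^w)=w\vartheta u^w$.
\end{proof}

Let $\Lambda_S$ be the exterior algebra over $\fam W$ on the closed forms
$\dlog e_s$, $s\in S$.

\begin{lem}\label{lem:dR}
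The inclusions $\Lambda_S\to\{\DR_c(A_S)\}_c\to\{\DR_c(e_S^{-m}A_S)\}_c$ are
pro-isomorphisms in the homotopy category of complexes of $\fam W$-modules.
\end{lem}

\begin{proof}
Use the coordinates of Lemma \ref{lem:AS}. Let $B(\ell)$ be the ring of
power-bounded functions on the affinoid where all $y_i$ and $z_j$ have valuation at
least $1/\ell$. The preimage of $Z(\ell)$ lies between the affinoids for $\ell$ and
$q\ell$. Its ring of power-bounded functions contains $A_S\otimes R(\ell)$, with
quotient killed by the discriminant of $A_S$, which divides a constant power of
$p$. So we may replace $A_S\otimes R(\ell)$ by $B(\ell)$ without changing the
pro-objects. We may assume $\ell>nm$. We may also use
$\dlog y_1,\dots,\dlog y_k$ and the $dz_j$ as a basis of $1$-forms, since it
differs from the $du_i$ by an invertible matrix over $A_S[1/p]$.

The module $B(\ell)$ is the completed sum of the lines
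$W\cdot p^{-\lfloor\delta/\ell\rfloor}f$. Here $f$ runs over the monomials not
divisible by $y_1\cdots y_{k+1}$, and $\delta=\deg f$. Decompose the de Rham complex
of $e_S^{-m}B(\ell)$ by multidegree in $y_1,\dots,y_k$ and the $z_j$.

In multidegree zero we have $f=e_S^m$, so $\delta=km<\ell$. This part is therefore
$\Lambda_S$. In any other multidegree, some Euler vector field acts by a nonzero
integer $i$ with $|i|\leq\delta+m+1$. Contraction with that vector field, divided by
$i$, is a contracting homotopy.

Restriction from $B(2\ell)$ to $B(\ell)$ gains at least $\delta/2\ell-1$ factors of
$p$, and
\[
 \log_p(\delta+m+1)\leq\delta/2\ell+O(\log\ell).
\]
So after restriction the homotopies have common denominator $p^{O(\log\ell)}$, and
they assemble. Thus a suitable transition map is homotopic to the projection onto
$\Lambda_S$. The same argument without $e_S^{-m}$ treats $A_S$.
\end{proof}

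The Lie algebra $\fp$ is the product of the scalars and $\fp'=\ker\vartheta$. The
latter is the semidirect product of $\gl_{n-1}$ and an abelian ideal on which the
center of $\gl_{n-1}$ acts by a nonzero weight. Hence $H^*(\fp')=H^*(\gl_{n-1})$,
an exterior algebra on classes of degrees $1,3,\dots,2n-3$. Therefore
\begin{equation}\label{par}
 C^\bullet(\fp;w)\simeq H^*(\gl_{n-1})\otimes
 \big[\fam W\xrightarrow{\,w\,}\fam W\vartheta\big].
\end{equation}

\begin{lem}\label{lem:char}
The group $G$ acts on the pro-module $\{H^s(\fg;\fam{\CK\otimes R_c})\}_c$ through
$\chi^w$. That is, the projector $[G:U]^{-1}\sum_{\gamma\in G/U}\chi(\gamma)^{-w}\gamma$
is the identity.
\end{lem}

\begin{proof}
The projector is compatible with long exact sequences. By \eqref{cube} and
Lemmas \ref{lem:gauge} and \ref{lem:dR}, it suffices to treat the coefficients
$A_S\otimes\omega^w$. Their pro-cohomology is $\Lambda_S\otimes H^*(\fp;w)$. We
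treat $w=0$ and $w\neq0$ separately. All estimates below are uniform in
$\gamma\in G$.

For $w=0$, this ring is generated by the $\dlog e_s$, by $\vartheta=du/u$, and by
the image of $H^*(\fg;F)$. This is because $H^*(\gl_n)\to H^*(\gl_{n-1})$ is onto.
The classes from $H^*(\fg;F)$ have invariant representatives. An element $\gamma$
changes each of the other generators by $\dlog f$ for some $f\in1+\fm_S$. This is a
coboundary, since $\log f\in\fam{A_S\otimes R_c}$ by Lemma \ref{lem:an}.

For $w\neq0$, the cohomology is a module over the ring just considered. By
\eqref{par}, it is generated by $\xi=\vartheta u^w=w^{-1}d(u^w)$. Write
$\gamma u=\chi(\gamma)fu$ with $f\in1+\fm$. Then
\[
 \chi(\gamma)^{-w}\gamma\xi-\xi=d\Big(\frac{f^w-1}{w}\,u^w\Big),
\]
and $(f^w-1)/w\in\fam{R_c}$, again by Lemma \ref{lem:an}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:int}]
The inclusions of the $\Lambda_S$ are strictly compatible as $S$ varies. So the
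pro-complex $\{C^\bullet(\fg;\fam{\CK\otimes R_c})\}_c$ has the cohomology of
\[
 \mathrm{Tot}_S(\Lambda_S)\otimes\big[\fam W\hookrightarrow p^{-m}\fam W\big]
 \otimes C^\bullet(\fp;w).
\]
The first factor is the tensor product, over $1\leq s\leq n-1$, of the complexes
$\fam W\to\fam W\oplus\fam W\dlog e_s$. It is thus equivalent to $\fam W$ in degree
$2n-2$. The second factor is equivalent to $\fam{W/p^m}$ in degree $1$.

Multiplication by $w$ on $W/p^m$ has kernel and cokernel isomorphic to
$W/p^{\min(m,\nu(w))}$. By \eqref{par}, we get $b_s$ copies of this module in degree
$s$. By Lemma \ref{lem:char}, taking $G$-invariants keeps exactly the $w$ divisible
by $p^n-1$. Now apply \eqref{lie}.
\end{proof}

\section{Computing near the boundary}\label{sec:bdy}

This section shows that the closed balls $Z_c$ see all of the cohomology.

\begin{prop}\label{prop:bdy}
The map $\fam{H^s(G;\CK)}\to\{\fam{H^s(G;\CK\otimes R_c)}\}_c$ is a
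pro-isomorphism.
\end{prop}

For $n=1$ we have $R_c=E_0$, so assume $n\geq2$.

\subsection{The two towers}

We use pro-\'etale cohomology with coefficients in finite locally free modules over
the completed integral structure sheaf $\hO^+$ \cite{Scholze}. It is the derived
limit of the \'etale cohomology of the reductions modulo $p^j$. Let $C$ be a
completed algebraic closure of $F$. Let $\varepsilon\in H^1(F;\BZ_p)$ be the
logarithm of the cyclotomic character.

We need two facts about a smooth affinoid $Y$ over $F$ with an affine semistable
formal model; see \cite[Section 4]{CK} and \cite[Sections 4--5]{BSSW}. The powers of
$p$ in them may depend on $Y$.
\begin{enumerate}
\item[(a)] The natural isomorphism $H^i(Y_C;\hO)\cong\Omega^i(Y_C)(-i)$ carries
$H^i(Y_C;\hO^+)$ onto an open bounded submodule $M^i(Y)$, with kernel killed by a
power of $p$.
\item[(b)] The cone of
$(1,\varepsilon)\colon\CO^+(Y)\oplus\CO^+(Y)[-1]\to\RG(Y;\hO^+)$ has cohomology
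killed by a power of $p$.
\end{enumerate}

Let $T=\BZ_p^n$, so that $V=T/p$, and let $J=\GL(T)$. Let $\CM_\infty\to\CM$ be the
$J$-torsor of trivializations of the Tate module of $\BG$. On $\CM_\infty$ we have
the Hodge-Tate map
\[
 h\colon T^\vee\to\omega\otimes\hO^+(-1).
\]
At a geometric point, after a choice of roots of unity, an element
$\lambda\in T^\vee$ is a homomorphism $\BG\to\widehat{\BG}_{\mathrm m}$, and
$h(\lambda)$ is its differential.

Let $\Omega\subset\mathbb P^{n-1}_F$ be the complement of the $\BQ_p$-rational
hyperplanes. The theorem of Faltings, in the form of \cite[Section 7]{SW}, says that
$h$ defines a $J$-equivariant pro-\'etale $G$-torsor $\CM_\infty\to\Omega$. Hence
there is a single stack
\[
 \CX=[\CM/G]=[\Omega/J],
\]
on which $\omega\otimes\hO$ is a Tate twist of the line bundle $\CO_\Omega(1)$. The
complex with terms
\[
 (\CK^+)^k=\bigoplus_{0<H_1<\dots<H_k\leq V}e(H_k)^{-m}\hO^+\otimes\omega^w
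\]
descends from $\CM_\infty$ to $\CX$.

\begin{lem}\label{lem:comp}
The maps $(1,\varepsilon)$ give isogenies, uniformly in $\ell$,
\begin{align*}
 \RG(G;\CK\otimes R(\ell))\oplus\RG(G;\CK\otimes R(\ell))[-1]
  &\to\RG([Z(\ell)/G];\CK^+),\\
 \RG(G;\CK)\oplus\RG(G;\CK)[-1]&\to\RG(\CX;\CK^+).
\end{align*}
\end{lem}

\begin{proof}
Following \cite{BSSW}, we first show that (b) holds uniformly for the balls
$Z(\ell)$. Over $F'=F(p^{1/\ell})$, the ball $Z(\ell)$ becomes the closed unit ball
$B$. The different of $F'/F$ divides $p$. So the direct image of $\hO^+$ along
$B_{F'}\to B$ contains $\CO_{F'}\otimes\hO^+$, with quotient killed by $p$. Hence (b)
for $B$ gives (b) for $B_{F'}$, with a bound independent of $\ell$. The map for
$Z(\ell)$ is a retract of this one, by the trace divided by $\ell$.

The map $\CK\otimes_{E_0}\hO^+\to\CK^+$ is injective, and its cokernel is killed by
the discriminants of the $A_S$. Since $\CK$ consists of finite free $E_0$-modules,
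the Cartan-Leray spectral sequence for $G$ gives the first isogeny.

For the second, take the derived limit over $\ell$. The inverse system of continuous
cochains $C^i(G;R(\ell))$ is pro-isomorphic to
$\prod_\alpha C^i(G;p^{-\lfloor|\alpha|/\ell\rfloor}W)$. Each factor is eventually
constant, so the derived limit is $C^i(G;E_0)$.
\end{proof}

The vertices of the Bruhat-Tits building are the homothety classes of lattices
$\Lambda\subset T^\vee[1/p]$. Each closed simplex $\sigma$ determines an affinoid
open $Y_\sigma\subset\Omega$ with an affine semistable model (see
\cite[Section 6]{Drinfeld} and \cite[Chapter 3]{RZ}). These affinoids cover $\Omega$,
they satisfy $Y_\sigma\cap Y_{\sigma'}=Y_{\sigma\cap\sigma'}$, and $\GL_n(\BQ_p)$
permutes them with finitely many orbits. If $\Lambda$ is a vertex of $\sigma$, then at
a rank one point of $Y_\sigma$ the valuations of the $h(\lambda)$, for
$\lambda\in\Lambda\setminus p\Lambda$, differ by at most $1$.

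Given $\Lambda$, choose a basis $\lambda_1,\dots,\lambda_n$ of $T^\vee$ such that
$\Lambda=\bigoplus p^{-d_i}\BZ_p\lambda_i$ with $d_1\leq\dots\leq d_n$. Call
$d_n-d_1$ the \emph{depth} of $\Lambda$. Since $h$ is integral on $T^\vee$, we have
\begin{equation}\label{deep}
 \val h(\lambda_i)\geq d_i-d_1-1\qquad\text{on }Y_\sigma .
\end{equation}
Let $\Omega_d$ be the union of the $Y_\sigma$ over the chambers $\sigma$ that have a
vertex of depth at most $d$. It is quasi-compact and $J$-stable.

\begin{lem}\label{lem:etale}
At a geometric point of rank one, let $\lambda\in T^\vee$ and $v\in V$ satisfy
$\lambda(v)\neq0$. Then $\val x_v<p^{2-\val h(\lambda)}$.
\end{lem}

\begin{proof}
Let $\beta=\val x_v$. The derivative of $\log_\BG$ is integral. So on the disc
$\val x\geq\beta$, the $j$th term of $\log_\BG(x)$ has valuation at least
$j\beta-\log_pj\geq\log_p\beta$.

Suppose that $\val h(\lambda)+\log_p\beta\geq2$. Then the identity of power series
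$\lambda(x)=\exp(h(\lambda)\log_\BG x)$ holds as an identity of functions on this
disc. As $\log_\BG x_v=0$, this forces $\lambda(v)=0$.
\end{proof}

\begin{lem}\label{lem:cofinal}
The families of open substacks $[Z_c/G]$ and $[\Omega_{c\kappa(m)}/J]$ of $\CX$ are
cofinal in each other as $c$ varies, uniformly in $m$.
\end{lem}

\begin{proof}
On $Z(\ell)$, the Weierstrass polynomial of $[p](x)$ shows that
$\val x_v\geq1/(p^n\ell)$. Suppose that a rank one point of $Z(\ell)$ lies over
$Y_\sigma$. By \eqref{deep} and Lemma \ref{lem:etale}, the vertices of $\sigma$ then
have depth at most $n+3+\log_p\ell$.

Conversely, the formal group at a point of $\Omega_d$ has an isogeny of degree at most
$p^{nd}$ to the formal group at a point of $\Omega_0$. On $\Omega_0$, the function
$\val\fm$ is bounded away from zero, by quasi-compactness. An isogeny of degree $p$
changes $\val\fm$ by at most a constant factor. Indeed, height is an isogeny
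invariant, so the images of $\fm$ under the source and target maps $E_0\to A_1$
generate ideals with the same radical. Hence $\val\fm\geq p^{-O(d+1)}$ on $\Omega_d$.
\end{proof}

\subsection{Vanishing far from the origin}

The next lemma gives uniformity in $m$ and $w$. The one after it gives uniformity over
the building.

\begin{lem}\label{lem:units}
Let $Y$ be a smooth affinoid over $F$. There are a finitely generated subgroup
$\Theta\subset\CO(Y)^\times$ and an integer $a$ with the following property. Let
$\widetilde Y\to Y$ be a pro-\'etale torsor under a profinite group, and let
$\varphi\in\hO(\widetilde Y)^\times$ be such that the lattice $\varphi\hO^+$ is
invariant. Then for some $\theta\in\Theta$,
\[
 p^a\theta\hO^+\subset\varphi\hO^+\subset p^{-a}\theta\hO^+ .
\]
\end{lem}

\begin{proof}
The Shilov boundary of $Y$ is finite, and its points are discretely valued. Evaluating
there embeds $\CO(Y)^\times/\CO^+(Y)^\times$ in a finitely generated abelian group.
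Choose $\Theta$ to map onto this quotient. Every rational linear combination of the
functions $\val\theta$ is then within a fixed distance of an integral one. So it
suffices to show that a positive power of $\varphi\hO^+$ is generated by a unit of
$\CO(Y)$.

The sheaf $\hO^\times/(1+p^2\hO^+)$ is pulled back from the \'etale sheaf
$\CO^\times/(1+p^2\CO^+)$. So the class of $\varphi$ is defined on a finite Galois
subcover. The product of its conjugates is a section over $Y$, and this section
generates a power of $\varphi\hO^+$. The obstruction to lifting it to $\CO(Y)^\times$
lies in
\[
 H^1_{\text{\'et}}(Y;1+p^2\CO^+)\cong H^1_{\text{\'et}}(Y;\CO^+).
\]
This group is torsion, since $Y$ is quasi-compact and $H^1_{\text{\'et}}(Y;\CO)=0$. So
a further power lifts.
\end{proof}

\begin{lem}\label{lem:unip}
Let $\fa$ be a lattice in the $n\times n$ matrices over $\BQ_p$ that is closed under
products and consists of topologically nilpotent elements. Let $1+\fa$ act continuously
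on a $p$-complete torsion-free module $M$, trivially modulo $p^2$. If $X\in\fa$ and
$X^2=0$, then $1+X$ acts trivially on $p^aH^s(1+p^3\fa;M)$. Here $a$ is a constant,
independent of $\fa$, $M$ and $X$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:laz}, we may work with $C^\bullet(p\fa;M)$. On this complex $1+X$
acts as $\exp(L_X)$, where $L_X$ is the Lie derivative. The operator $L_X$ is the sum
of two commuting operators. One comes from $M$ and is divisible by $p^2$. The other
comes from $\mathrm{ad}X$ and is nilpotent of order at most $2^{n^2}$. So the chain map
$\sum_jL_X^j/(j+1)!$ converges and has constant denominator. Its product with $L_X$ is
$\exp(L_X)-1$, and $pL_X$ is null-homotopic by Cartan's formula.
\end{proof}

\begin{prop}\label{prop:far}
There is a constant $c_0$ such that, for $d\geq c_0\kappa(m)$, the restriction
\[
 \RG(\CX;\CK^+)\to\RG([\Omega_d/J];\CK^+)
\]
is an isogeny, uniformly in $d$.
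\end{prop}

\begin{proof}
Compute both sides by the \v Cech complexes of the covers by chambers. In each \v Cech
degree, the fiber of the restriction is a product of complexes
$\RG([Y_\sigma/J'];\CK^+)$. Here $J'\subset J$ is the stabilizer of a tuple of chambers
with intersection $\sigma$, and all vertices of $\sigma$ have depth greater than $d$.
It suffices to show that the cohomology of these complexes is uniformly torsion. We
proceed in four steps.

\emph{Step 1: choice of subgroups.} Choose a vertex $\Lambda$ of $\sigma$, an element
$\lambda_0\in\Lambda\setminus p\Lambda$, and a group $\Theta$ for $Y_\sigma$ as in
Lemma \ref{lem:units}. For large $r$, the group $1+p^r\End(\Lambda)$ has three
properties:
\begin{itemize}
\item it fixes all chambers that contain $\sigma$;
\item it acts trivially modulo $p^2$ on the modules $M^i(Y_\sigma)$;
\item it multiplies $h(\lambda_0)$ and the elements of $\Theta$ by elements of
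$1+p^2\CO^+(Y_\sigma)$.
\end{itemize}
Make these choices for one simplex in each $\GL_n(\BQ_p)$-orbit and translate them. Then
$r$ is a constant, and so are the bounds in (a) and in Lemma \ref{lem:units}. Put
\[
 \fa=\End(T^\vee)\cap p^r\End(\Lambda).
\]
We have $1+\fa\subset J'\subset J\cap\GL(\Lambda)$. So the index of $U_0=1+p^3\fa$ in $J'$
is bounded by a constant.

Take $\lambda_i$ and $d_i$ as in \eqref{deep}. There is a $j$ with $d_{j+1}-d_j>d/n$, and
we choose $c_0$ so that $d/n\geq r$. Let $V'\subset V$ be the common kernel of
$\lambda_{j+1},\dots,\lambda_n$. It is a proper subspace.

For $i\leq j<i'$, consider the elementary matrix $X$ that sends $\lambda_i$ to
$\lambda_{i'}$. It has square zero and lies in $\fa$. Let $U_1\subset J'$ be generated by
$U_0$ and these elements $1+X$. Then $U_0$ is normal in $U_1$. The image of $U_1$ in
$\GL(V)$ is the unipotent group $N=\Hom(V/V',V')$, and the image of $U_0$ is trivial. By
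transfer, we may replace $J'$ by $U_1$.

\emph{Step 2: simplifying the lattices.} By \eqref{deep} and Lemma \ref{lem:etale}, we have
$\val x_v<p^{3-d/n}$ on $Y_\sigma$ for all $v\notin V'$. Choose $c_0$ so that also
$mp^{n+3-d/n}\leq1$. Then $(e(H)/e(H\cap V'))^m$ divides $p$ for every subspace $H$. For
$H'\subset V'$, put
\[
 \CL(H')=e(H')^{-m}\hO^+\otimes\omega^w .
\]
Up to isogeny, we may replace $\CK^+$ by the $U_1$-stable subcomplex $\CK'$ whose summand
at a flag $H_1<\dots<H_k$ is $\CL(H_k\cap V')$.

\emph{Step 3: an acyclic subcomplex.} Let $\CK''\subset\CK'$ consist of the cochains that
are constant on $N$-orbits of flags. Every flag is compatible with some splitting of
$V\to V/V'$, and $N$ permutes the splittings transitively. So the map
$H\mapsto(H\cap V',(H+V')/V')$ identifies $N$-orbits of flags with chains in the product
poset
\[
 Q=\mathrm{Sub}(V')\times\mathrm{Sub}(V/V').
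\]
Thus $\CK''$ is the normalized cochain complex of the pair $(Q,Q\setminus\{0\})$ with
coefficients $(H',H'')\mapsto\CL(H')$.

The poset map $(H',H'')\mapsto(H',V/V')$ dominates the identity and preserves the
coefficients. It lands in $Q\setminus\{0\}$, since $V'\neq V$. Hence restriction from $Q$ to
$Q\setminus\{0\}$ is a homotopy equivalence on cochains, and $\CK''$ is acyclic.

Each term of $\CK'/\CK''$ is a sum of sheaves $\CL(H')\otimes\rho$. Here $\rho$ is a
permutation $\BZ_p[N]$-module divided by its invariants, so the norm element of $N$ kills
$\rho$. It remains to show that $H^s([Y_\sigma/U_1];\CL(H')\otimes\rho)$ is uniformly
torsion.

\emph{Step 4: the remaining terms.} Apply Lemma \ref{lem:units} to
$\varphi=e(H')^{-m}(u/h(\lambda_0))^w$, on the preimage of $Y_\sigma$ in $\CM_\infty$ with the
$p$-power roots of unity adjoined. Over $C$, this lets us replace $\CL(H')$, up to isogeny, by
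the free $\hO^+$-module on $\theta\,h(\lambda_0)^w$ for some $\theta\in\Theta$. By (a), its
cohomology on $(Y_\sigma)_C$ is
\[
 M=M^i(Y_\sigma)\cdot\theta\,h(\lambda_0)^w
\]
up to uniform torsion. By Step 1, $1+\fa$ acts trivially on $M/p^2$, whatever $\theta$ and $w$
may be.

Restriction from $U_1$ to $U_0$ has uniformly torsion kernel. It sends
$H^s(U_1;M\otimes\rho)$ into the $U_1$-invariants of $H^s(U_0;M)\otimes\rho$. By
Lemma \ref{lem:unip}, the group $U_1$ acts trivially on $p^aH^s(U_0;M)$. So for an invariant
class $\xi$,
\[
 |N|\,p^a\xi=\sum_{g\in N}(1\otimes g)\,p^a\xi=0 .
\]
Hence $H^s(U_1;M\otimes\rho)$ is uniformly torsion.

The same follows for the coefficients modulo $p^j$, uniformly in $j$. Apply the Cartan-Leray
spectral sequences, first for $U_1$ and then for the Galois group of $F$, and take the derived
limit over $j$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bdy}]
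By Proposition \ref{prop:far} and Lemma \ref{lem:cofinal}, the map
\[
 \fam{H^s(\CX;\CK^+)}\to\{\fam{H^s([Z_c/G];\CK^+)}\}_c
\]
is a pro-isomorphism. By Lemma \ref{lem:comp}, it is the direct sum of the map in question and
the corresponding map in degree $s-1$.
\end{proof}

\section{Proof of Theorem \ref{thm}}

Consider the spectral sequences of Proposition \ref{prop:ss}, for all $m$ at once.
Lemma \ref{lem:flag} and Propositions \ref{prop:int} and \ref{prop:bdy} give, for each $s$, an
isomorphism of $\fam W$-modules
\[
 \fam{W/p^\mu}^{\oplus b_s}\cong\fam{E_2^{s,2w}} .
\]
Represent the images of the generators by families of elements, and multiply by a power of
$\varpi$. This gives homomorphisms
\begin{equation}\label{E2}
 (W/p^{\mu(m,w)})^{\oplus b_s}\to E_2^{s,2w}
\end{equation}
that become an isomorphism after applying $\fam-$. By Lemma \ref{lem:flag} and \eqref{cube}, each
$E_2^{s,2w}$ is killed by a power of $p$. So the kernels and cokernels of \eqref{E2} are
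negligible. In particular, $w\cdot E_2^{s,2w}$ is negligible.

Only the degrees $s\leq2s_0$ matter for the abutment, so a single constant serves for all of
them. A nonzero differential goes from weight $w$ to a weight $w'$ with $0<w'-w\leq s_0$. Its
image becomes negligible after multiplication by $w$, and also after multiplication by $w'$.
Since $w'-w$ is bounded, the image is negligible.

Fix a stem $t$. At most $s_0+1$ weights contribute to it, and they lie in an interval of
constant length. Choose among them a weight $w$ with $\nu(w)$ largest. The valuations of the
others are bounded by a constant, so their contributions are negligible. Put $s=2w-t$. Then
$W\otimes\pi_{2m+1+t}\Phi_{K(n)}S^{2m+1}$ is killed by a power of $p$. It is connected to
$(W/p^{\mu(m,w)})^{\oplus b_s}$ by a zigzag of constant length, whose maps have negligible kernels
and cokernels.

Let $\Pi$ be the direct sum in the theorem. Enlarge $s_0$ if necessary so that $b_s=0$ for
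$s>s_0$. A weight $(p^n-1)a$ has valuation $\nu(a)$. So $W\otimes\Pi$ is the sum of
$(W/p^{\mu(m,w)})^{\oplus b_s}$ and a negligible module.

It remains to descend from $W$ to $\BZ_p$. A module $M$ over either ring that is killed by a
power of $p$ is a direct sum of cyclic modules. Let $l_1(M)\geq l_2(M)\geq\cdots$ be the largest
lengths of its cyclic summands, counted with multiplicity and padded with zeros. These numbers do
not increase on passing to submodules or quotients. They satisfy
$l_i(p^jM)=\max(l_i(M)-j,0)$, and they are unchanged by tensoring with $W$. The zigzag therefore
shows that
\[
 \big|\,l_i(\pi_{2m+1+t}\Phi_{K(n)}S^{2m+1})-l_i(\Pi)\,\big|\leq c'\kappa(m)
 \qquad\text{for all } i,
\]
with $c'$ a constant independent of $m$ and $t$.

Map the $i$th cyclic summand of $\Pi$ to the $i$th cyclic summand of the homotopy group, by an
injection or a surjection according to their lengths. The kernel and cokernel of the resulting
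map are killed by $p^{c'\kappa(m)}$, which is at most $(m+1)^c$ for a constant $c$. This proves
Theorem \ref{thm}. Corollary \ref{cor} follows, since $b_{2n-1}=1$. \qed

\end{document}
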